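\documentclass[letterpaper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\li}{li}
\DeclareMathOperator{\re}{Re}
\newcommand{\dist}{\mathrm{d}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Qc}{\mathcal{Q}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\MF}{\mathcal{MF}}
\newcommand{\PMF}{\mathcal{PMF}}
\newcommand{\Ga}{\Gamma}
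\newcommand{\ga}{\gamma}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\ba}{\backslash}
\newcommand{\hT}{\widehat{\mathcal{T}}}
\newcommand{\hU}{\widehat{U}}
\newcommand{\hV}{\widehat{V}}

\begin{document}

\title[Exponential mixing and counting for subgroups of MCG]{Exponential mixing and counting for subgroups of mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Teichm\"uller geodesic flow is exponentially mixing for the Bowen--Margulis measure of every non-elementary statistically convex cocompact subgroup of a mapping class group. We also count orbit points and closed geodesics of such a subgroup with power-saving error terms. This covers all non-elementary convex cocompact subgroups, with no condition on the critical exponent or on the strata containing their axes. The main ingredient is a fractal uncertainty principle for the cross-ratio on $\mathcal{PMF}$, which we deduce from the integrality and the locally finite rank of the intersection form.
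\end{abstract}

\maketitle

\section{Introduction}

Throughout, $S$ is a connected orientable surface of finite type with $\chi(S)<0$. We write $\Mod(S)$ for its mapping class group and $(\Tc,\dist)$ for its Teichm\"uller space with the Teichm\"uller metric. A pseudo-Anosov element $g$ with stretch factor $\la_g$ translates its axis in $\Tc$ by $\len(g)=\log\la_g$.

Let $\Ga<\Mod(S)$ be \emph{non-elementary}, meaning that two of its pseudo-Anosov elements have no common fixed point in $\PMF$. Fix $o\in\Tc$ and put $|\ga|:=\dist(o,\ga o)$. The \emph{critical exponent} of a subset $B\subset\Ga$ is
$$
\delta(B):=\inf\Big\{s>0:\sum_{\ga\in B}e^{-s|\ga|}<\infty\Big\},
$$
and we set $\delta:=\delta(\Ga)\in(0,\infty)$. Let $O_M$ be the set of $\ga\in\Ga$ such that some geodesic segment from the ball $B(o,M)$ to the ball $B(\ga o,M)$ has its interior outside the $M$-neighborhood of $\Ga o$. Following Yang \cite{Yang}, we call $\Ga$ \emph{statistically convex cocompact} if
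$$
\delta(O_M)<\delta\quad\text{for some }M>0.
$$
This class contains the non-elementary convex cocompact subgroups of Farb--Mosher \cite{FM}. It also contains infinite-index subgroups with Dehn twists, and the full mapping class group of a closed surface \cite{Yang}.

By a \emph{closed geodesic} of $\Ga\ba\Tc$ we mean the $\Ga$-orbit of the oriented axis of a pseudo-Anosov element of $\Ga$. Its length is the least translation length of such an element. Our first theorem counts orbit points and closed geodesics. Here $\li(x)=\int_2^x du/\log u$.

\begin{theorem}[Counting with power saving]\label{thm:count}
Let $\Ga<\Mod(S)$ be non-elementary and statistically convex cocompact. There exists $\eps>0$ with the following properties.
\begin{enumerate}
\item For all $X,Y\in\Tc$ there exists $C_{X,Y}>0$ such that
$$
\#\{\ga\in\Ga:\dist(X,\ga Y)\le R\}=C_{X,Y}\,e^{\delta R}+O\big(e^{(\delta-\eps)R}\big).
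$$
\item For every sufficiently large compact set $\Kc\subset\Ga\ba\Tc$, the number of closed geodesics of length at most $R$ that meet $\Kc$ is
$$
\li(e^{\delta R})+O\big(e^{(\delta-\eps)R}\big).
$$
\end{enumerate}
\end{theorem}

If $\Ga$ is convex cocompact, then one compact set meets every closed geodesic, so (2) counts all of them.

Our second theorem concerns the flow. We regard the space $\Qc$ of unit area quadratic differentials over $\Tc$ as the set of filling pairs $(\xi,\eta)\in\MF\times\MF$ with intersection number $i(\xi,\eta)=1$. The Teichm\"uller geodesic flow is then
$$
\phi_t(\xi,\eta)=(e^t\xi,e^{-t}\eta).
$$
Patterson--Sullivan theory attaches to $\Ga$ a flow-invariant measure $m_\Ga$ on $\Ga\ba\Qc$, the \emph{Bowen--Margulis measure}; see Section \ref{sec:mix}. We call a function on $\Ga\ba\Qc$ Lipschitz if its lift is locally Lipschitz for the piecewise-linear structure of $\MF\times\MF$.

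\begin{theorem}[Exponential mixing]\label{thm:mix}
Let $\Ga<\Mod(S)$ be non-elementary and statistically convex cocompact. Then $m_\Ga$ is finite; normalize it to have mass one. There exists $\eps>0$ such that, for all compactly supported Lipschitz functions $\psi_1,\psi_2$ on $\Ga\ba\Qc$ and all $t\ge0$,
$$
\int\psi_1\cdot(\psi_2\circ\phi_t)\,dm_\Ga=\int\psi_1\,dm_\Ga\int\psi_2\,dm_\Ga+O(e^{-\eps t}).
$$
The implied constant depends on $\psi_1,\psi_2$ only through their supports and Lipschitz norms.
\end{theorem}

The qualitative theory behind these statements is recent. Choi--Kim \cite{CK} proved that the translation lengths of any non-elementary subgroup generate a dense subgroup of $\mathbb{R}$. This non-arithmeticity is the input needed in the work of Gekhtman \cite{Gek} and Gekhtman--Ma \cite{GekMa}, which gives mixing and the leading term of the orbit count when $m_\Ga$ is finite. It provides no rate. For the full mapping class group, the leading terms are due to Athreya--Bufetov--Eskin--Mirzakhani \cite{ABEM} and Eskin--Mirzakhani \cite{EM}.

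Exponential error terms are available in the following related settings:
\begin{enumerate}
\item $\mathrm{SL}_2(\mathbb{R})$-invariant measures for the Teichm\"uller flow, by Avila--Gou\"ezel--Yoccoz \cite{AGY}, Avila--Resende \cite{AR} and Avila--Gou\"ezel \cite{AG}. Arana-Herrera \cite{AH} proved Theorem \ref{thm:count}(1) for the full mapping class group of a closed surface.
\item Convex cocompact and geometrically finite groups in rank one, by Naud \cite{Naud}, Stoyanov \cite{Sto}, Li--Pan \cite{LP} and Khalil \cite{Kha}. These results apply to finitely generated Veech groups acting on their Teichm\"uller disks.
\item Anosov subgroups of Lie groups, by Chow--Sarkar \cite{CS} and Delarue--Monclair--Sanders \cite{DMS}.
\end{enumerate}

A general subgroup of $\Mod(S)$ fits none of these settings. Its Bowen--Margulis measure need not be $\mathrm{SL}_2(\mathbb{R})$-invariant, and its axes may lie in several strata. Its action on $\PMF$ is only piecewise projective, and is not conformal. We know of no earlier error term for a non-elementary convex cocompact subgroup that does not preserve a Teichm\"uller disk.

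\begin{remark}
Every non-elementary subgroup contains a non-elementary convex cocompact one \cite[Theorem 1.4]{FM}, so Theorem \ref{thm:count}(2) is a quantitative strengthening of the theorem of Choi--Kim. Our $\eps$ is not explicit, and we do not know whether statistical convex cocompactness is necessary for exponential mixing.
\end{remark}

\subsection{On the proof}
We work throughout with the intersection form $i$. Near a pair of distinct pseudo-Anosov foliations it is a kernel of finite rank. We choose a product of open subsets of the limit set on which its rank is as small as possible. This rank is at least two, by a local version of the argument of Choi--Kim. By minimality, the elements of $\Ga$ that return to the product act \emph{invertibly} on a finite-dimensional space of functions. Since intersection numbers of curves are integers, their inverses obey an exponential bound. This gives two-sided bounds for cross-ratios at every scale, which replace the usual smooth non-integrability condition.

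Next we adjust the product so that the returning elements form a free semigroup on countably many letters. A theorem of Yang shows that the letters have exponential tails. Extremal length lets us treat points of $\Tc$ and foliations alike, so a single coding serves for orbit points, closed geodesics and correlations. Finally, we prove a power decay estimate for sums with oscillating kernel $i(\xi,\eta)^{\ii t}$, where $\ii=\sqrt{-1}$, and turn it into a spectral gap.

\begin{remark}
The decay estimate is proved by the method of Dolgopyat \cite{Dol}, arranged as in the fractal uncertainty principle of Dyatlov--Jin \cite{DJ}; see also \cite{BLT}. Those papers assume regular or doubling measures. Here the relevant scale in one variable depends on the other variable and has unbounded jumps, so we use stopping times. The free semigroup is modeled on the nice sets of one-dimensional dynamics \cite{PRL}.
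\end{remark}

\section{Proof of the exponential error terms}

From now on $\Ga$ is non-elementary and statistically convex cocompact. The letters $C$ and $\eps$ denote positive constants that may change from line to line, and $\asymp$ means equality up to a bounded factor.

\subsection{Measured foliations and extremal length}

We exclude $0$ from $\MF$, identify measured foliations with measured laminations, and identify subsets of $\PMF$ with cones in $\MF$. General references are \cite{FLP,PH}. Let $|\xi|_X$ be the square root of the extremal length of $\xi\in\MF$ on $X\in\Tc$, and put $\|\xi\|:=|\xi|_o$. A pair $(\xi,\eta)$ \emph{fills} if $i(\xi,\cdot)+i(\eta,\cdot)>0$ on $\MF$. We use the following classical facts \cite{Ker,HM,GM}.
\begin{itemize}
\item We have $e^{\dist(X,Y)}=\max_\xi|\xi|_X/|\xi|_Y$.
\item The identification of $\Qc$ with the filling pairs of intersection number one is a homeomorphism. The point $X$ below $(\xi,\eta)\in\Qc$ satisfies $|\xi|_X=|\eta|_X=1$. Flow lines project to unit speed geodesics.
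\item We have $i(\xi,\eta)\le|\xi|_X|\eta|_X$, with equality exactly when $(\xi,\eta)$ fills and its geodesic contains $X$. For each $\eta$ there is a unique $\xi=:\iota_X(\eta)$ with $|\xi|_X=1$ and $i(\xi,\eta)=|\eta|_X$.
\end{itemize}
As in Miyachi \cite{Miy}, extend $i$ to a symmetric invariant function on $\hT:=\Tc\sqcup\MF$ by
$$
i(X,Y):=e^{\dist(X,Y)},\qquad i(X,\xi):=|\xi|_X\qquad(X,Y\in\Tc,\ \xi\in\MF).
$$
The facts above give
\begin{equation}\label{eq:triangle}
i(Z,Z')\le i(Z,P)\,i(P,Z')\qquad(Z,Z'\in\hT,\ P\in\Tc).
\end{equation}

We give $\MF$ the metric
$$
\dist_{\MF}(\xi,\xi'):=\sup_{\|\eta\|=1}|i(\xi,\eta)-i(\xi',\eta)|,
$$
for which each $\ga$ is $e^{|\ga|}$-Lipschitz. The intersection form is Lipschitz in Dehn--Thurston coordinates \cite{LS}, and these coordinates are piecewise-linear functions of finitely many intersection numbers \cite{FLP}. Hence $\dist_{\MF}$ defines the Lipschitz structure of Theorem \ref{thm:mix}, and there are finitely many simple closed curves $\alpha_j$ with
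\begin{equation}\label{eq:curves}
\dist_{\MF}(\xi,\xi')\le C\max_j|i(\xi,\alpha_j)-i(\xi',\alpha_j)|.
\end{equation}

A pseudo-Anosov element $g$ has foliations $g^\pm$ with $gg^\pm=\la_g^{\pm1}g^\pm$, and acts on $\PMF$ with north-south dynamics. We call $g^\pm$ \emph{pseudo-Anosov foliations}. They are minimal and filling, and $i(\xi,g^\pm)=0$ only when $[\xi]=[g^\pm]$. The stabilizer of $[g^+]$ is an extension of $\mathbb{Z}$ with finite kernel, and its elements of infinite order are pseudo-Anosov with fixed points $[g^\pm]$. The limit set $\La\subset\PMF$ of $\Ga$ is perfect and $\Ga$-minimal, and the pairs $([g^+],[g^-])$ with $g\in\Ga$ pseudo-Anosov are dense in $\La\times\La$; see \cite{MP} and \cite[Section 2]{CK}.

\subsection{The rank of the intersection form}

\begin{definition}[Rank]
For $U,V\subset\PMF$, the \emph{rank} of $U\times V$ is the dimension of the span of the functions $i(\xi,\cdot)|_V$ with $\xi\in U$. Exchanging $U$ and $V$ does not change it.
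\end{definition}

The next lemma is a form of the bilinearity of $i$ on a pair of transverse train tracks. We prove it in a way that does not depend on strata.

\begin{lemma}\label{lem:finite}
Two projectively distinct pseudo-Anosov foliations $x,y$ have neighborhoods $U,V\subset\PMF$ such that $U\times V$ has finite rank.
\end{lemma}

\begin{proof}
Fix a complete hyperbolic metric of finite area on $S$. All measured laminations lie in one compact subset of $S$. If $U,V$ are small, then the angles at which leaves of $\xi\in U$ cross leaves of $\eta\in V$ are bounded below. Otherwise a limit would give a simple geodesic in the compact part that crosses neither $x$ nor $y$. A minimal sublamination of its closure would then equal both supports, which is impossible.

Let $L_1$ be the closure, in the space of geodesics of $\mathbb{H}^2$, of the set of lifted leaves of elements of $U$. Define $L_2$ from $V$ in the same way. Both sets are totally disconnected. Indeed, a nontrivial connected family of geodesics sweeps out an open set, whereas the union of all simple geodesics is nowhere dense \cite{BS}.

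The set of crossing pairs is open in $L_1\times L_2$, and $\pi_1(S)$ acts on it freely and properly. The angle bound makes the action cocompact. There is therefore a compact open fundamental domain, and it is a finite disjoint union of products $A_k\times B_k$. Regarding laminations as geodesic currents \cite{Bon}, we obtain $i(\xi,\eta)=\sum_k\xi(A_k)\eta(B_k)$ on $U\times V$.
\end{proof}

The following is a local form of non-arithmeticity. The argument, which combines convexity with a linear recurrence, is due to Choi--Kim \cite[Section 2.3]{CK}.

\begin{lemma}\label{lem:two}
If $U,V$ are non-empty open subsets of $\La$, then $U\times V$ has rank at least two.
\end{lemma}

\begin{proof}
Choose a pseudo-Anosov $g\in\Ga$ with $(g^+,g^-)\in U\times V$, and an invariant train track $\tau$ for $g$ suited to $g^+$. Every lamination near $g^+$ is carried by one of the finitely many diagonal extensions of $\tau$. The $g$-image of each such extension is carried by one of them; see \cite{PP} and \cite[Section 4]{MM}. Take a pseudo-Anosov foliation $z\in\La\smallsetminus\{[g^\pm]\}$ near $g^+$. After replacing $z$ by an iterate and $g$ by a power, one extension $\tau'$ carries both $z$ and $g\tau'$.

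Let $P$ be the cone of non-negative weights on $\tau'$, so that $z,g^+\in P$. Then $g$ acts on $P$ by a linear map $A$ of the span of $P$. This map is invertible because $g$ is injective. The function $f:=i(\cdot,z)$ is convex on $P$: adding weights amounts to resolving crossings, which does not increase intersection numbers (see \cite[Theorem A.1]{Mir}).

By Lemma \ref{lem:finite} and the density of curves, $f$ agrees near $g^+$ with a finite linear combination of intersection numbers with curves. So $f$ is piecewise linear there, with finitely many pieces $L_1,\dots,L_m$. Each $L_j$ agrees with $f$ on a non-empty open subset of $P$, and convexity gives $L_j\le f$ on all of $P$.

Suppose that the rank is at most one. For large $k,l$, the minor formed by $g^kz,g^+\in U$ and $g^{-l}z,g^-\in V$ vanishes. This means that
$$
f(A^nz)=C_z\la_g^n\quad\text{for all large }n,\qquad C_z:=\frac{i(z,g^-)\,i(g^+,z)}{i(g^+,g^-)}>0.
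$$
Since $[A^nz]\to[g^+]$, the sequence $\prod_j(L_j(A^nz)-C_z\la_g^n)$ vanishes for large $n$. It is a matrix coefficient of the powers of the invertible map $(A\oplus\la_g)^{\otimes m}$, so by Cayley--Hamilton it vanishes at $n=0$ as well. Thus $C_z=L_j(z)\le i(z,z)=0$ for some $j$, a contradiction.
\end{proof}

Choose non-empty open sets $U_*,V_*\subset\La$ for which the rank $p$ of $U_*\times V_*$ is minimal. Then $2\le p<\infty$, and every product of non-empty open subsets of $U_*$ and $V_*$ has rank $p$.

Let $\Ga_0$ be the finite normal subgroup of $\Ga$ that fixes $\La$ pointwise. An element $\ga\in\Ga\smallsetminus\Ga_0$ has nowhere dense fixed set in $\La$. To see this, suppose that $\ga$ fixes a neighborhood of $[h^+]$ in $\La$, with $h\in\Ga$ pseudo-Anosov. Then $\ga$ commutes with a power of $h$, so it fixes $\La\smallsetminus\{[h^-]\}$ and hence $\La$.

We can therefore choose projectively distinct attracting foliations
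$$
x_0\in U_*,\qquad y_0\in V_*,\qquad i(x_0,y_0)=1,
$$
of pseudo-Anosov elements of $\Ga$, such that only $\Ga_0$ fixes both $[x_0]$ and $[y_0]$. Indeed, once $x_0$ is chosen, $y_0$ has to avoid only finitely many nowhere dense sets.

Fix $\Ga_0$-invariant compact neighborhoods $U_0$ of $[x_0]$ and $V_0$ of $[y_0]$ in $\PMF$, each the closure of its interior. We take them so small that $U_0\cap\La\subset U_*$ and $V_0\cap\La\subset V_*$, that $U_0\times V_0$ has finite rank, and that all its pairs fill. By compactness, for $(\xi,\eta)\in U_0\times V_0$ we have
\begin{equation}\label{eq:near}
i(\xi,\eta)\asymp\|\xi\|\,\|\eta\|,\qquad \dist(o,Y)=\big|\log\|\xi\|\big|+O(1),
\end{equation}
where $Y$ is the point on the geodesic of $(\xi,\eta)$ with $|\xi|_Y=1$. Here and below, each statement about $U_0$ has a symmetric counterpart for $V_0$, which we use freely.

\subsection{Cross-ratios and a free semigroup}

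Recall from \cite{CK} the cross-ratio
$$
[\xi,\xi',\eta,\eta']=\frac{i(\xi,\eta')\,i(\xi',\eta)}{i(\xi,\eta)\,i(\xi',\eta')}.
$$
For $\xi,\xi'\in U_0$, set
$$
D^+(\xi,\xi'):=\sup_{\eta,\eta'\in V_0}\big|\log[\xi,\xi',\eta,\eta']\big|.
$$
Define $D^+_\La$ by taking the supremum over $V_0\cap\La$ only, and define $D^-$ and $D^-_\La$ on $V_0$ symmetrically. Put $\theta:=1/10$.

\begin{lemma}\label{lem:metric}
\begin{enumerate}
\item If $\xi,\xi'\in U_0$ and $\eta\in V_0$ satisfy $i(\xi,\eta)=i(\xi',\eta)=1$, then $\dist_{\MF}(\xi,\xi')\le C\,D^+(\xi,\xi')/\|\eta\|$. In particular, $D^+$ is a metric inducing the topology of $U_0\subset\PMF$.
\item There are $\Ga_0$-invariant neighborhoods $U_1\subset U_0$ and $V_1\subset V_0$ of $[x_0]$ and $[y_0]$ with the following property. If $\ga\in\Ga$ satisfies $\ga U_0\subset U_1$ and $\ga^{-1}V_0\subset V_1$, then $\ga$ contracts $D^+$ and $D^+_\La$ by the factor $\theta$, and $\ga^{-1}$ contracts $D^-$ and $D^-_\La$ by the factor $\theta$.
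\end{enumerate}
\end{lemma}

\begin{proof}
(1) We may assume $\|\eta\|=1$. Fix $h\in\Ga$ with $h\alpha_j\in V_0$ for all the curves in \eqref{eq:curves}. Applying \eqref{eq:curves} to $h^{-1}\xi$ and $h^{-1}\xi'$ gives
$$
\dist_{\MF}(\xi,\xi')\le C\max_j|i(\xi,h\alpha_j)-i(\xi',h\alpha_j)|\le C\,D^+(\xi,\xi').
$$

(2) Normalize $i(\xi,y_0)=i(\xi',y_0)=1$ and let $f:=i(\xi,\cdot)-i(\xi',\cdot)$, viewed as a function on foliations of norm one. On any $W\subset V_0$ containing $[y_0]$, the oscillation of $\log(i(\xi,\cdot)/i(\xi',\cdot))$ is comparable to $\sup_W|f|$, uniformly in $W$. The functions $f$ lie in a finite-dimensional space of continuous functions vanishing at $[y_0]$. Hence $\sup_{V_1}|f|\le o(1)\sup_{V_0}|f|$ as $V_1$ shrinks to $[y_0]$, uniformly in $f$. The same holds for their restrictions to $V_0\cap\La$. Since $D^+(\ga\xi,\ga\xi')$ is the oscillation over $\ga^{-1}V_0$, and $D^+_\La(\ga\xi,\ga\xi')$ is the oscillation over $\ga^{-1}V_0\cap\La$, the claim follows.
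\end{proof}

Let $\Cc$ be the set of $\ga\in\Ga$ such that $\ga U_0\subset U_1$, $\ga^{-1}V_0\subset V_1$, and
$$
i(\ga\xi,\eta)\ge2\,i(f\xi,\eta)\quad\text{for all }\xi\in U_0,\ \eta\in V_0,\ f\in\Ga_0.
$$
It is a semigroup, invariant under multiplication by $\Ga_0$ on both sides. Define
$$
r(\ga):=\log i(\ga x_0,y_0),\qquad\Phi(\xi,\eta):=\log\frac{i(\xi,\eta)}{i(\xi,y_0)\,i(x_0,\eta)}.
$$
The function $\Phi$ is scale invariant and bounded on $U_0\times V_0$, and it is $1$-Lipschitz in each variable for $D^\pm$. For $\ga\in\Cc\cup\{1\}$ and $(\xi,\eta)\in U_0\times V_0$, the definitions give
\begin{equation}\label{eq:identity}
\log i(\ga\xi,\eta)=r(\ga)+\Phi(\ga\xi,\eta)+\Phi(\xi,\ga^{-1}y_0)+\log\big(i(\xi,y_0)\,i(x_0,\eta)\big).
\end{equation}
For $\ga,\ga'\in\Cc$ we have $r(\ga)\ge\log2$ and $r(\ga\ga')\ge r(\ga)+\log2$. Moreover,
\begin{equation}\label{eq:r}
r(\ga\ga')=r(\ga)+r(\ga')+O(1),\qquad|\ga|=r(\ga)+O(1).
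\end{equation}
The first estimate follows from \eqref{eq:identity}. For the second, apply \eqref{eq:near} to $(\ga x_0,y_0)$ and to its translate $(x_0,\ga^{-1}y_0)$.

Say that $\ga$ \emph{returns} to $U\times V$ if $\ga U\cap U$ and $\ga V\cap V$ are both non-empty.

\begin{lemma}\label{lem:return}
Every $\ga\in\Ga$ that returns to a sufficiently small neighborhood of $([x_0],[y_0])$ belongs to $\Cc\cup\Ga_0\cup\Cc^{-1}$.
\end{lemma}

\begin{proof}
Otherwise there are elements $\ga_k$ outside this set, and foliations of norm one with $[\xi_k],[\xi_k']\to[x_0]$ and $[\eta_k],[\eta_k']\to[y_0]$, such that
$$
\ga_k\xi_k'=s_k\xi_k,\qquad\ga_k\eta_k'=s_k'\eta_k.
$$
Invariance of $i$ gives $s_ks_k'\to1$. Inverting $\ga_k$ if necessary, assume $s_k\ge1$.

Suppose that $s_k$ is bounded along a subsequence. Then $\|\ga_kz\|\asymp i(\ga_kz,\xi_k)+i(\ga_kz,\eta_k)\asymp\|z\|$ for all $z\in\MF$, so $|\ga_k|$ is bounded. A further subsequence is constant and fixes $[x_0]$ and $[y_0]$. It then lies in $\Ga_0$, a contradiction.

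So $s_k\to\infty$. For $z\in U_0$ of norm one, $i(\ga_kz,\xi_k)=O(1/s_k)$ and $i(\ga_kz,\eta_k)\asymp s_k$. Hence $\|\ga_kz\|\to\infty$ and $[\ga_kz]\to[x_0]$, uniformly in $z$. Likewise $\ga_k^{-1}V_0$ shrinks to $[y_0]$. By \eqref{eq:near}, $\ga_k\in\Cc$ for large $k$, again a contradiction.
\end{proof}

\begin{proposition}[Markov rectangle]\label{prop:nice}
There are $\Ga_0$-invariant open neighborhoods $U\subset U_0$ of $[x_0]$ and $V\subset V_0$ of $[y_0]$ such that every element returning to $U\times V$ lies in $\Sigma\cup\Ga_0\cup\Sigma^{-1}$, where
$$
\Sigma:=\{\ga\in\Cc:\ga\overline U\subset U,\ \ga^{-1}\overline V\subset V\}.
$$
\end{proposition}

\begin{proof}
Let $B_k^+$ and $B_k^-$ be the open $D^\pm$-balls of radius $k\rho$ about $[x_0]$ and $[y_0]$. Choose $\rho$ so small that $B_3^\pm$ are open in $\PMF$ and Lemma \ref{lem:return} applies to $B_3^+\times B_3^-$. Let $\Cc'$ be the set of elements of $\Cc$ that return to $B_2^+\times B_2^-$. By contraction, $\ga^{-1}y_0\in B_3^-$ for $\ga\in\Cc'$.

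A \emph{chain} is a sequence of sets $\ga_1B_2^+,\dots,\ga_nB_2^+$, with $\ga_j\in\Cc'$, in which consecutive sets intersect. We claim that a chain is contained in $\ga_jB_3^+$, where $j$ minimizes $r(\ga_j)$. By induction on $n$, each non-empty subchain left after deleting the $j$-th set lies in some $\ga_lB_3^+$ that meets $\ga_jB_2^+$. The element $h=\ga_j^{-1}\ga_l$ sends $\ga_l^{-1}y_0$ to $\ga_j^{-1}y_0$, so it returns to $B_3^+\times B_3^-$. The minimality of $r(\ga_j)$ excludes $h\in\Cc^{-1}$. If $h\in\Ga_0$, then $hB_3^+=B_3^+$. If $h\in\Cc$, then $hB_3^+$ meets $B_2^+$ and has diameter at most $6\theta\rho<\rho$, so it lies in $B_3^+$. This proves the claim.

Thus every chain has diameter at most $6\theta\rho$. Let $U$ be the union of $B_1^+$ and all chains whose first set meets $B_1^+$. Then $\overline U\subset B_2^+$. If $\ga\in\Cc'$ and $\ga B_2^+$ meets $U$, then $\ga B_2^+\subset U$ by construction. Define $V$ in the same way from the sets $\ga^{-1}B_2^-$. An element of $\Cc$ that returns to $U\times V$ belongs to $\Cc'$, and therefore to $\Sigma$.
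\end{proof}

Order $\Ga/\Ga_0$ by declaring $h<h'$ when $h^{-1}h'\in\Sigma$. Then $h<h'$ implies $h'U\subset hU$ and $hV\subset h'V$.

\begin{definition}[Markers]
A \emph{marker} of a pair of foliations $(\xi,\eta)$ is an element $h\in\Ga/\Ga_0$ with $\xi\in hU$ and $\eta\in hV$.
\end{definition}

By Proposition \ref{prop:nice}, the markers of a pair are totally ordered. Anything between two markers is a marker. For $\ga\in\Sigma$, the interval from $1$ to $\ga$ consists of markers of $(\ga x_0,y_0)$, and it is finite because $r$ grows by at least $\log2$ at each step. Hence $\Sigma/\Ga_0$ is freely generated by its indecomposable elements.

Let $\Ac\subset\Sigma$ be a set of representatives for them, called \emph{letters}. Let $\Ac^*$ be the set of finite words, including the empty word, and identify a word with its product in $\Ga$. Each element of $\Sigma\cup\Ga_0$ lies in $w\Ga_0$ for a unique $w\in\Ac^*$.

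We say that a function $f$ on $\Ac^*$ has \emph{Lipschitz norm} at most $B$ if $|f|\le B$, and $|f(w)-f(w')|\le B\theta^k$ whenever $w,w'$ have the same first $k$ letters and the same last $k$ letters.

\subsection{Inner markers and the growth gap}

We now extend $U$ and $V$ to subsets of $\hT$, so as to code finite geodesic segments. For a constant $K>1$, define $\hU\subset\hT$ by
\begin{align*}
\hU\cap\MF&:=\{\xi\in U:i(\xi,y_0)\ge K\},\\
\hU\cap\Tc&:=\{Y:\iota_Y(\eta)\in\hU\cap\MF\text{ for all }\eta\in V_0\},
\end{align*}
and define $\hV$ symmetrically. Fix $K$ so large that $i(\xi,\eta)>1$ for all foliations $\xi\in\hU$ and $\eta\in\hV$. Both sets are $\Ga_0$-invariant. Since $\iota_{\ga Y}(\eta)=\ga\,\iota_Y(\ga^{-1}\eta)$, we have $\ga\hU\subset\hU$ and $\ga^{-1}\hV\subset\hV$ for $\ga\in\Sigma$. Put
$$
\hU^\circ:=\hU\smallsetminus\Sigma\hU,\qquad\hV^\circ:=\hV\smallsetminus\Sigma^{-1}\hV.
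$$
An \emph{inner marker} of $(Y,X)\in\hT\times\hT$ is an element $h\in\Ga/\Ga_0$ with $Y\in h\hU$ and $X\in h\hV$. We fix coset representatives for $\Ga/\Ga_0$, including $1$.

\begin{lemma}[Decomposition]\label{lem:decomp}
\begin{enumerate}
\item The inner markers of a pair form a finite totally ordered set.
\item For $Y\in\hU$ and $X\in\hV$, the function
$$
w\mapsto\log i(wY,X)-r(w)-\log\big(i(Y,o)\,i(X,o)\big)
$$
on $\Ac^*$ has Lipschitz norm bounded independently of $X,Y$.
\item Let $X,Y\in\hT$. Consider the triples $(a,w,b)$ in which $a$ is a coset representative with $a^{-1}X\in\hV^\circ$, $w\in\Ac^*$, and $b\in\Ga$ satisfies $bY\in\hU^\circ$. The map $(a,w,b)\mapsto awb$ is a bijection from these triples to the set of $\ga\in\Ga$ such that $(\ga Y,X)$ has an inner marker.
\end{enumerate}
\end{lemma}

\begin{proof}
To a pair $(Y,X)$ with an inner marker we attach foliations $(\xi,\eta)$ such that $i(\xi,\eta)=i(Y,X)$ and every inner marker of $(Y,X)$ is an inner marker of $(\xi,\eta)$. If $X,Y\in\MF$, take the pair itself. If only $Y$ lies in $\Tc$, take $(\iota_Y(X),X)$. If only $X$ does, take $(Y,\iota_X(Y))$.

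Suppose that $X,Y\in\Tc$, and translate an inner marker to $1$. Maximize $i(\xi,\eta)$ over $\xi\in U_0$ and $\eta\in V_0$ with $|\xi|_Y=|\eta|_X=1$. At a maximum, $\xi=\iota_Y(\eta)\in\hU$ and $\eta=\iota_X(\xi)\in\hV$. So the geodesic of $(\xi,\eta)$ contains $X$ and $Y$. It reaches $X$ first, since $|\xi|_X=i(\xi,\eta)>1$. Thus $(\xi,\eta)$ is the normalized pair of the oriented geodesic from $X$ to $Y$. In particular it does not depend on the chosen inner marker, and $i(\xi,\eta)=e^{\dist(X,Y)}$.

(1) Inner markers are markers of $(\xi,\eta)$, so they are totally ordered. If there are $n\ge1$ of them, then $i(\xi,\eta)\ge2^{n-1}$.

(2) Let $N(Y):=\{\xi\in U_0:|\xi|_Y=1\}$ if $Y\in\Tc$, and $N(Y):=\{Y\}$ otherwise. Define $N(X)\subset V_0$ likewise. Both $1$ and $w$ are inner markers of $(wY,X)$, so the attached pair and \eqref{eq:triangle} show that
$$
i(wY,X)=\max\{i(w\xi,\eta):\xi\in N(Y),\ \eta\in N(X)\}.
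$$
By \eqref{eq:identity} and Lemma \ref{lem:metric}(2), the quantity $\log i(w\xi,\eta)-r(w)$ changes by $O(\theta^k)$ when $w$ is replaced by a word with the same first and last $k$ letters. This is uniform in $\xi,\eta$, so it also holds for the maximum. It remains to bound our function at the empty word. For the pair $(\xi,\eta)$ attached to $(Y,X)$, \eqref{eq:near} gives $i(Y,X)\asymp\|\xi\|\,\|\eta\|\asymp i(Y,o)\,i(X,o)$, as required.

(3) Given $\ga$, let $a$ and $aw$ be the first and last inner markers of $(\ga Y,X)$, and put $b=(aw)^{-1}\ga$. Their being first and last says exactly that $a^{-1}X\in\hV^\circ$ and $bY\in\hU^\circ$. Conversely, for any such triple, $a$ and $aw$ are inner markers of $(awbY,X)$, and by (1) they are the first and the last.
\end{proof}

\begin{lemma}\label{lem:criterion}
Let $h\in\Ga$ and let $x\in hU$ be a pseudo-Anosov foliation. Then $Z\in\hT$ belongs to $h\hU$ whenever $i(Z,x)/i(Z,o)$ is small enough and $i(Z,o)$ is large enough.
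\end{lemma}

\begin{proof}
We may take $h=1$. For $Z\in\MF$ the claim follows from compactness, since $i(\cdot,x)$ vanishes only at $[x]$. Let $Z\in\Tc$. Choose $\xi'$ with $|\xi'|_Z=1$ and $\|\xi'\|=i(Z,o)$. Then $i(\xi',x)\le i(Z,x)$, so $\xi'\in U$. For $\eta\in V_0$ of norm one, the foliation $\xi=\iota_Z(\eta)$ satisfies
$$
\|\xi\|\ge i(\xi,\eta)=|\eta|_Z\ge i(\xi',\eta)\asymp i(Z,o),\qquad i(\xi,x)\le i(Z,x).
$$
So $\xi\in\hU$ by the case of foliations.
\end{proof}

Statistical convex cocompactness enters only through the following theorem of Yang \cite[Theorem C]{Yang}. It applies because pseudo-Anosov elements are contracting \cite{Min}.
\begin{quote}
There is $\beta>0$ such that, for every $f\in\Ga$, we have $\delta(B_f)<\delta$. Here $B_f$ is the set of $\ga\in\Ga$ for which no $h\in\Ga$ has both $ho$ and $hfo$ within distance $\beta$ of the segment $[o,\ga o]$.
\end{quote}
Let $\Ga(R)$ be the set of $\ga\in\Ga$ for which some pair $(Y,X)\in\hT\times\hT$ \emph{without} inner markers satisfies
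\begin{equation}\label{eq:join}
i(X,o)\le e^R,\qquad i(Y,\ga o)\le e^R,\qquad i(Y,X)\ge e^{|\ga|-R}.
\end{equation}

\begin{proposition}[Growth gap]\label{prop:gap}
There is $0<\delta_0<\delta$ such that the series $\sum_{\ga\in\Ga(R)}e^{-\delta_0|\ga|}$ converges for every $R>0$.
\end{proposition}

\begin{proof}
North-south dynamics and the density of pairs of fixed points show that $\Ga$ acts topologically transitively on $\La\times\La$. So $U\times V$ meets a translate of $V\times U$ inside $\La\times\La$. Hence there is a pseudo-Anosov $g\in\Ga$ such that both $(g^+,g^-)$ and $(g^-,g^+)$ have markers. Let $f=g^{2k}$, where $k$ is large and independent of $R$, and in particular $|f|\ge12\beta+1$. Fix $\delta_0\in(\delta(B_f),\delta)$ and an integer $n\ge2R$.

If $\ga\notin B_f$, then $\ga=hf^{\pm1}h'$ with $|h|+|f|+|h'|\le|\ga|+4\beta$. Repeat this subdivision on $h$ and $h'$, until either all remaining pieces lie in $B_f$ or there are $3n$ factors $f^{\pm1}$. In the first case, $\ga$ is a product of boundedly many elements of $B_f\cup\{f^{\pm1}\}$ whose displacements add up to at most $|\ga|+12\beta n$. The sum of $e^{-\delta_0|\ga|}$ over such $\ga$ converges. We show that in the second case every pair satisfying \eqref{eq:join} has an inner marker.

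The subdivision gives a broken geodesic from $o$ to $\ga o$ of length at most $|\ga|+12\beta n$. To each of its segments $[P,Q]$ assign the two numbers
$$
\dist(P,Q)-\log\frac{i(Y,P)}{i(Y,Q)},\qquad\dist(P,Q)-\log\frac{i(X,Q)}{i(X,P)}.
$$
They are non-negative by \eqref{eq:triangle}. Since $i(Y,o)$ and $i(X,\ga o)$ are at least $e^{|\ga|-2R}$, their total over all segments is at most $24\beta n+6R$. So for one of the middle $n$ factors $f^{\pm1}$, both numbers are at most $24\beta+3$. For this segment, $\dist(o,Q)$ and $\dist(P,\ga o)$ are at most $|\ga|+12\beta n-n|f|\le|\ga|-2R$. By \eqref{eq:triangle} and \eqref{eq:join}, it follows that $i(Y,Q)\ge1$ and $i(X,P)\ge1$.

After translating, and inverting $g$ if necessary, we have $P=g^{-k}o$ and $Q=g^ko$. Then \eqref{eq:triangle} gives
$$
i(Y,o)\ge C^{-1}\la_g^k\,i(Y,Q),\qquad i(Y,g^+)\le C\la_g^{-k}\,i(Y,Q),
$$
with $C$ independent of $k$ and $R$. The same estimates hold for $X,P,g^-$. If $k$ is large, Lemma \ref{lem:criterion} shows that a fixed marker of $(g^+,g^-)$ is an inner marker of $(Y,X)$.
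\end{proof}

\begin{lemma}\label{lem:ends}
We have $\sum_{c\in\Ac}e^{-\delta_0r(c)}<\infty$. Moreover, if $X,Y\in\hT$ satisfy $i(X,o),i(Y,o)\le e^R$, then
$$
\sum_a i(a^{-1}X,o)^{-\delta_0}+\sum_b i(bY,o)^{-\delta_0}\le C(R).
$$
The sums run over $a\in\Ga$ with $a^{-1}X\in\hV^\circ$ and $i(a^{-1}X,o)\ge e^{|a|-R}$, and over $b\in\Ga$ with $bY\in\hU^\circ$ and $i(bY,o)\ge e^{|b|-R}$.
\end{lemma}

\begin{proof}
Note that $x_0\notin\hU$ and $y_0\notin\hV$. For a letter $c$, the markers $1$ and $c$ of $(cx_0,y_0)$ are consecutive. An inner marker $h\le1$ would give $y_0\in\hV$, and an inner marker $h\ge c$ would give $x_0\in\hU$. So this pair has no inner marker, and \eqref{eq:r} gives $\Ac\subset\Ga(C)$.

For $a$ as in the statement, consider $(ax_0,X)$. Put $\eta=X$ if $X\in\MF$, and $\eta=\iota_X(ax_0)$ otherwise. Both $a$ and any inner marker $h$ of $(ax_0,X)$ are markers of $(ax_0,\eta)$, so they are comparable. But $h\ge a$ gives $x_0\in\hU$, and $h<a$ contradicts $a^{-1}X\in\hV^\circ$. So there is no inner marker. Lemma \ref{lem:decomp}(2), applied to $Kx_0$, gives $i(ax_0,X)\asymp i(a^{-1}X,o)$. Hence $a\in\Ga(R+C)$. The pair $(bY,y_0)$ shows in the same way that $b\in\Ga(R+C)$. Now apply Proposition \ref{prop:gap}.
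\end{proof}

\subsection{Transfer operators}

Give $\Omega:=\Ac^{\mathbb{N}}$ the metric $\theta^k$, where $k$ is the length of the longest common prefix. Write $[w]$ for the cylinder of a word $w$. The map
$$
\om\mapsto\xi_\om:=\lim_n[\om_1\cdots\om_nx_0]\in U_0\cap\La
$$
is Lipschitz for $D^+$. Consider the cocycle
\begin{equation}\label{eq:cocycle}
r(w,\om):=\log\frac{i(w\xi_\om,y_0)}{i(\xi_\om,y_0)}=r(w)+\Phi(\xi_\om,w^{-1}y_0),
\end{equation}
and the operators
$$
\Lc_sf(\om):=\sum_{c\in\Ac}e^{-s\,r(c,\om)}f(c\om)
$$
on bounded Lipschitz functions. By Lemma \ref{lem:ends}, they depend holomorphically on $s=\sigma+\ii t$ for $\sigma>\delta_0$.

We recall the Ruelle--Perron--Frobenius theorem for a countable full shift; see \cite[Chapter 2]{MU} and \cite{AD}. For real $\sigma>\delta_0$, the operator $\Lc_\sigma$ has a simple leading eigenvalue $\la(\sigma)$ and a spectral gap. Its eigenfunction satisfies $h_\sigma\asymp1$. Its eigenmeasure $\nu_\sigma$ is a probability measure with $\int h_\sigma\,d\nu_\sigma=1$ and $\nu_\sigma[w]\asymp\la(\sigma)^{-n}e^{-\sigma r(w)}$ for $w\in\Ac^n$. For $\sigma$ near $\delta$ we have
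\begin{equation}\label{eq:LY}
\begin{aligned}
\|\Lc_s^nf\|_\infty&\le C\la(\sigma)^n\|f\|_\infty,\\
\Lip(\Lc_s^nf)&\le C\la(\sigma)^n\big(|s|\,\|f\|_\infty+\theta^n\Lip f\big).
\end{aligned}
\end{equation}
Finally, the spectral radius of $\Lc_{\sigma+\ii t}$ is less than $\la(\sigma)$, unless there is a Lipschitz function $u$ with $|u|=1$ for which
\begin{equation}\label{eq:cobound}
e^{-\ii t\,r(c,\om)}u(c\om)/u(\om)\quad\text{is independent of $c$ and $\om$.}
\end{equation}

For $\sigma>\delta_0$, the series $\sum_{\ga\in\Ga}e^{-\sigma|\ga|}$ and $\sum_{w\in\Ac^*}e^{-\sigma r(w)}$ converge together. One implication is \eqref{eq:r}. The other follows from Lemma \ref{lem:decomp} with $X=Y=o$, Proposition \ref{prop:gap} and Lemma \ref{lem:ends}. Also $r\ge n\log2$ on $\Ac^n$, so $(\log\la)'\le-\log2$. Consequently,
\begin{equation}\label{eq:pressure}
\la(\delta)=1,\qquad\la'(\delta)<0,\qquad\sum_{w\in\Ac^n}e^{-\delta r(w)}\asymp1.
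\end{equation}
We write $\nu:=\nu_\delta$.

\subsection{Cancellation from cross-ratios}

For $w\in\Ac^*$, set
$$
\kappa(w):=\sup\big\{\big|\log[w\xi,w\xi',\eta,\eta']\big|:\xi,\xi'\in U_0\cap\La,\ \eta,\eta'\in V_0\cap\La\big\}.
$$
For words $I,J$, put $\La_I^+:=I(U_0\cap\La)$ and $\La_J^-:=J^{-1}(V_0\cap\La)$. Then $\kappa(w)$ is both the $D_\La^+$-diameter of $\La_w^+$ and the $D_\La^-$-diameter of $\La_w^-$. The mixed difference
$$
\Delta(\xi,\xi';\eta,\eta'):=\Phi(\xi,\eta)-\Phi(\xi,\eta')-\Phi(\xi',\eta)+\Phi(\xi',\eta')
$$
equals $-\log[\xi,\xi',\eta,\eta']$. Hence
\begin{equation}\label{eq:upper}
|\Delta(\xi,\xi';\eta,\eta')|\le\kappa(JI)\qquad(\xi,\xi'\in\La_I^+,\ \eta,\eta'\in\La_J^-).
\end{equation}
The next lemma is where we use the minimality of the rank.

\begin{lemma}[Cross-ratios at all scales]\label{lem:kappa}
We have $\kappa(\varnothing)>0$, and there are $C_0,\eps_1>0$ with the following properties.
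\begin{enumerate}
\item For $c\in\Ac$ and $w\in\Ac^*$, both $\kappa(cw)$ and $\kappa(wc)$ lie between $e^{-C_0r(c)}\kappa(w)$ and $\theta\kappa(w)$.
\item For every large $N$ there is a finite set $\Bc\subset\Ac^N$ such that, for all words $I,J$, some $u_1,u_2,v_1,v_2\in\Bc$ satisfy
$$
|\Delta(\xi_1,\xi_2;\eta_1,\eta_2)|\ge\eps_1\kappa(JI)\quad\text{for all }\xi_k\in\La^+_{Iu_k},\ \eta_k\in\La^-_{v_kJ}.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
The inequality $\kappa(\varnothing)>0$ follows from Lemma \ref{lem:two}.

(1) The upper bounds are Lemma \ref{lem:metric}(2). Let $E$ be the span of the functions $\hat\xi:=i(\xi,\cdot)|_{V_0}$ with $\xi\in U_0$. A letter $c$ acts on $E$ by $f\mapsto f\circ c^{-1}$, which sends $\hat\xi$ to $\widehat{c\xi}$. For the supremum norm over foliations of norm one, this operator has norm at most $e^{|c|}$. The functions $\hat\alpha$, for simple closed curves $\alpha\in U_0$, generate a $c$-invariant lattice in $E$. Indeed, they span $E$ and take integer values on curves in $V_0$, and evaluation on finitely many such curves is injective on $E$. So the eigenvalues of $c$ on $E$ are algebraic integers of degree at most $\dim E$, all of whose conjugates have modulus at most $e^{|c|}$. Each non-zero eigenvalue therefore has modulus at least $e^{-|c|\dim E}$.

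Let $E_\La$ be the span of the restrictions $\hat\xi|_{V_0\cap\La}$ with $\xi\in U_0\cap\La$. It is a $p$-dimensional subquotient of $E$, on which $c$ induces a map $A_c$. The dimension of the image of $A_c$ is the rank of $\La_c^+\times(V_0\cap\La)$, which is $p$ by minimality. So $A_c$ is invertible. The eigenvalue bound controls its determinant from below, and with \eqref{eq:r} we get $\|A_c^{\pm1}\|\le e^{Cr(c)}$.

For $\xi,\xi'\in U_0\cap\La$, the definition of the cross-ratio gives
$$
D^+_\La(\xi,\xi')\asymp\frac{\|\hat\xi\wedge\hat\xi'\|}{\|\hat\xi\|\,\|\hat\xi'\|},
$$
with norms taken in $E_\La$ and $\bigwedge^2E_\La$. Thus $c$ shrinks $D_\La^+$ by a factor of at most $C\|A_c\|^2\|A_c^{-1}\|^2$. This is the lower bound for $\kappa(cw)$, and the one for $\kappa(wc)$ is symmetric.

(2) A pseudo-Anosov $g\in\Ga$ with $(g^+,g^-)\in U\times V$ belongs to $\Sigma$, by Proposition \ref{prop:nice}. Looking at its powers, we see that for every $N$ there are $u,v\in\Ac^N$ with $g^+\in\La_u^+$ and $g^-\in\La_v^-$. Since $(U\cap\La)\times(V\cap\La)$ has rank $p$, we can choose such attracting points $x_1,\dots,x_p$ and such repelling points $y_1,\dots,y_p$ for which the matrix $(i(x_j,y_k))$ is invertible. Let $\Bc$ consist of the corresponding words of length $N$.

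Let $\xi\in U_0\cap\La$ and $\eta\in V_0\cap\La$ have norm one. Expanding in these bases gives
$$
i(w\xi,\eta)=\sum_{j,k}a_j(\xi)\,b_k(\eta)\,i(wx_j,y_k),
$$
with bounded coefficients independent of $w$. All intersection numbers here are comparable to $e^{r(w)}$. Taking $2\times2$ minors, we find $\eps_1>0$ such that, for every $w$, some indices satisfy $|\log[wx_j,wx_{j'},y_k,y_{k'}]|\ge2\eps_1\kappa(w)$.

For $w=JI$, this bounds $|\Delta|$ from below at the points $Ix_j$, $Ix_{j'}$, $J^{-1}y_k$, $J^{-1}y_{k'}$. By \eqref{eq:upper} and (1), moving one of these four points within its set $\La^+_{Iu}$ or $\La^-_{vJ}$ changes $\Delta$ by at most $\theta^N\kappa(JI)$. So it suffices to have $4\theta^N\le\eps_1$.
\end{proof}

\begin{proposition}[Uncertainty principle]\label{prop:fup}
There is $\eps>0$ such that, for all large $|t|$, all $n\ge\log|t|$, and all $\psi:\Ac^n\to\mathbb{C}$ with $|\psi|\le1$,
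$$
\int\Big|\sum_{w\in\Ac^n}e^{-\delta r(w)}\psi(w)\,e^{\ii t\Phi(\xi_\om,w^{-1}y_0)}\Big|^2d\nu(\om)\le C|t|^{-\eps}.
$$
\end{proposition}

\begin{proof}
Choose $w\in\Ac^n$ with probability proportional to $e^{-\delta r(w)}$, and choose $\om$ independently with law $\nu$. We read $w$ from right to left, and $\om$ from left to right. In both cases, \eqref{eq:r} and \eqref{eq:pressure} give
\begin{equation}\label{eq:cond}
\mathbb{P}(\text{the next letters form }u\mid\text{the letters already read})\asymp e^{-\delta r(u)}.
\end{equation}
Fix $N$ and $\Bc$ as in Lemma \ref{lem:kappa}, with $100\theta^N\le\eps_1$. Let $p_0>0$ be a lower bound for the probabilities \eqref{eq:cond} with $u\in\Bc$. Put $T:=\log|t|$ and $m:=\lfloor\eps_2T\rfloor$. We will choose constants $\eps_2\le1/N$, then $M>1$, then $\zeta\in(0,1/2)$, in this order.

\medskip
\emph{Step 1: majorants.} For a word $J$ of length $jN$ with $0\le j\le m$, put $y_J:=J^{-1}y_0$ and
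$$
F_J(\om):=\mathbb{E}\big(\psi(w)\,e^{\ii t(\Phi(\xi_\om,w^{-1}y_0)-\Phi(\xi_\om,y_J))}\ \big|\ w\text{ ends with }J\big).
$$
Since $\Phi(\cdot,y_0)=0$, we have to bound $\int|F_\varnothing|^2d\nu$. For $j<m$,
$$
F_J=\sum_{v\in\Ac^N}p_v z_v,\qquad z_v(\om):=e^{\ii t(\Phi(\xi_\om,y_{vJ})-\Phi(\xi_\om,y_J))}F_{vJ}(\om),
$$
where $p_v$ is the conditional probability that $v$ precedes $J$. Set $H_J:=1$ for $j=m$. For $j<m$ define, by descending induction,
\begin{gather*}
G_J^2:=\sum_vp_vH_{vJ}^2,\qquad\Dc_J:=\{\om:|F_J(\om)|^2\le(1-\zeta)G_J(\om)^2\},\\
H_J^2:=(1-\zeta\mathbf{1}_{\Dc_J})\,G_J^2,
\end{gather*}
with $G_J,H_J>0$. Cauchy--Schwarz gives $|F_J|\le H_J$ by induction. Write $J_j$ for the suffix of $w$ of length $jN$. Unwinding the definition of $H_\varnothing$, we obtain
\begin{equation}\label{eq:product}
\int|F_\varnothing|^2d\nu\le\mathbb{E}\prod_{j<m}\big(1-\zeta\mathbf{1}_{\Dc_{J_j}}(\om)\big).
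\end{equation}
We also have
\begin{equation}\label{eq:reg}
|F_J(\om)-F_J(\om')|\le4|t|\kappa(JI)\,H_J(\om)\qquad(\om,\om'\in[I]).
\end{equation}
For $j=m$ this follows from \eqref{eq:upper}. For $j<m$, induction and \eqref{eq:upper} bound the left side by $(1+4\theta^N)|t|\kappa(JI)G_J(\om)$, and $G_J\le\sqrt2H_J$.

\medskip
\emph{Step 2: a gain at one scale.} We claim that if $\zeta$ is small in terms of $M$, then for $j<m$,
\begin{equation}\label{eq:gain}
M^{-1}\le|t|\kappa(JI)\le1\quad\Longrightarrow\quad[Iu]\subset\Dc_J\text{ for some }u\in\Bc.
\end{equation}
Put $\tau:=|t|\kappa(JI)$, and take $u_1,u_2,v_1,v_2$ from Lemma \ref{lem:kappa}(2). Suppose that there are points $\om\in[Iu_1]$ and $\om'\in[Iu_2]$ outside $\Dc_J$. At both points,
$$
\sum_vp_v|z_v-F_J|^2+\sum_vp_v\big(H_{vJ}^2-|z_v|^2\big)=G_J^2-|F_J|^2<\zeta G_J^2.
$$
All terms on the left are non-negative, and $p_v\ge p_0$ for $v\in\Bc$. So for small $\zeta$ and $v\in\Bc$, at both points we have
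$$
z_v/F_J=1+O(\sqrt\zeta),\qquad H_{vJ}\le2|F_{vJ}|.
$$
By \eqref{eq:reg}, the ratio $F_{vJ}(\om)/F_{vJ}(\om')$ and its inverse are then within $8\theta^N\tau$ of $1$. Put $\Delta=\Delta(\xi_\om,\xi_{\om'};y_{v_1J},y_{v_2J})$. Then
$$
1+O(\sqrt\zeta)=\frac{z_{v_1}(\om)\,z_{v_2}(\om')}{z_{v_2}(\om)\,z_{v_1}(\om')}=e^{\ii t\Delta}\,\frac{F_{v_1J}(\om)}{F_{v_1J}(\om')}\,\frac{F_{v_2J}(\om')}{F_{v_2J}(\om)}.
$$
Since $\eps_1\tau\le|t\Delta|\le1$, this yields
$$
\eps_1\tau/2\le|e^{\ii t\Delta}-1|\le24\theta^N\tau+O(\sqrt\zeta).
$$
Hence $\eps_1/(4M)\le O(\sqrt\zeta)$, which fails for small $\zeta$. This proves \eqref{eq:gain}.

\medskip
\emph{Step 3: many scales occur.} Put $\eps_0:=\delta-\delta_0$. By \eqref{eq:cond} and Lemma \ref{lem:ends}, the conditional expectation of $e^{\eps_0r(c)}$ for the next letter $c$ is bounded. Choose $\eps_2$ small. Markov's inequality then shows that, outside an event of probability $O(|t|^{-\eps})$, the sum of $r(c)$ over the last $mN$ letters of $w$ is at most $T/(2C_0)$. Fix such a $w$. By Lemma \ref{lem:kappa}(1), $|t|\kappa(J_j)>1$ for all $j\le m$.

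Let $I_k$ be the prefix of $\om$ of length $k$. For $j<m$, let $k(j)$ be the least $k$ with $|t|\kappa(J_jI_k)\le1$. Then $1\le k(j)\le T$ for large $|t|$, because $\theta<1/e$. If $k(j)=k$, then
$$
1<|t|\kappa(J_jI_{k-1})\le e^{C_0r(\om_k)}.
$$
The middle term shrinks at least by the factor $\theta^N$ when $j$ increases by one. So at most $C_1r(\om_k)$ indices $j$ have $k(j)=k$, for a constant $C_1$.

For $R_0>0$, put $b(c):=C_1r(c)$ if $r(c)>R_0$, and $b(c):=0$ otherwise. The conditional expectation of $e^{\eps_0b(\om_k)/C_1}$ is at most
$$
1+C\sum_{r(c)>R_0}e^{-\delta_0r(c)},
$$
which tends to $1$ as $R_0\to\infty$. By Markov's inequality, we can fix $R_0$ so that $\sum_{k\le T}b(\om_k)\le m/2$ outside an event of probability $O(|t|^{-\eps})$.

Call $k$ \emph{good} if $r(\om_k)\le R_0$ and $k=k(j)$ for some $j<m$. Outside the event just described, there are at least $m/(2C_1R_0)$ good indices. Set $M:=e^{C_0R_0}$ and choose $\zeta$ by Step 2.

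\medskip
\emph{Step 4: conclusion.} Whether $k$ is good depends only on $I_k$. If it is, choose the least $j$ with $k(j)=k$. Then \eqref{eq:gain} applies to $J_j$ and $I_k$. So, with conditional probability at least $p_0$, the next $N$ letters force $\om\in\Dc_{J_j}$. Call this a success. Different good indices correspond to different $j$.

Make a trial at the first good index, then at the first good index at least $N$ later, and so on. Make $m':=\lfloor m/(2C_1R_0N)\rfloor$ trials in total, counting a trial that never takes place as a success. Each trial is decided before the next one begins, so
$$
\mathbb{E}\,(1-\zeta)^{\#\text{successes}}\le(1-\zeta p_0)^{m'}.
$$
Outside the events of Step 3, all $m'$ trials take place. Hence the right side of \eqref{eq:product} is at most $(1-\zeta p_0)^{m'}+O(|t|^{-\eps})$. Since $m'\asymp\log|t|$, the proposition follows.
\end{proof}

\subsection{Dirichlet series}

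We use the two-constants theorem in the following form. Let a holomorphic function with values in a Banach space be bounded by $M_1$ on a closed disk, and by $M_0\le M_1$ on its vertical diameter. At an interior point it is then bounded by $M_0^{1-\alpha}M_1^\alpha$. Here $\alpha<1$ depends only on the relative position of the point, and tends to $0$ at the center.

\begin{proposition}[Spectral gap]\label{prop:spectral}
For every $t_0>0$ there are $C,\eps>0$ such that
$$
\|\Lc_{\sigma+\ii t}^n\|\le C(1+|t|)^Ce^{-\eps n}\qquad(|\sigma-\delta|\le\eps,\ |t|\ge t_0,\ n\ge0).
$$
\end{proposition}

\begin{proof}
First let $|t|$ be large and $s=\delta+\ii t$. Use the norm $\|f\|_t:=\|f\|_\infty+\Lip(f)/|t|$, for which the powers of $\Lc_s$ are uniformly bounded by \eqref{eq:LY}. Let $\|f\|_t\le1$ and $n_1:=\lceil2\log|t|\rceil$, and fix $\om_*\in\Omega$. By \eqref{eq:cocycle},
$$
\Lc_s^{n_1}f(\om)=\sum_{w\in\Ac^{n_1}}e^{-\delta r(w)}\psi(w)\,e^{-s\Phi(\xi_\om,w^{-1}y_0)}+O(|t|^{-1}),
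$$
where $\psi(w):=e^{-\ii t\,r(w)}f(w\om_*)$. Keep $\psi$ fixed, and replace $s$ in the sum by a variable $z$ in the disk of radius $2\delta$ about $\ii t$. We get a bounded holomorphic function with values in $L^2(\nu)$. By Proposition \ref{prop:fup}, it is $O(|t|^{-\eps})$ on the vertical diameter. The two-constants theorem shows that $f_1:=\Lc_s^{n_1}f$ satisfies $\int|f_1|\,d\nu\le C|t|^{-\eps}$.

Now take $n_2:=\lceil C'\log|t|\rceil$ with $C'$ large. The spectral gap of $\Lc_\delta$ gives
$$
|\Lc_s^{n_2}f_1|\le\Lc_\delta^{n_2}|f_1|\le C\int|f_1|\,d\nu+C|t|^{-1}\le C|t|^{-\eps}.
$$
Applying \eqref{eq:LY} for $n_1$ further steps, we obtain $\|\Lc_s^{2n_1+n_2}\|_t\le C|t|^{-\eps}$.

Thus, for some $n_3\asymp\log|t|$, we have $\|\Lc_z^{n_3}\|_t\le C|t|^{-\eps}$ on the vertical diameter of a disk of fixed small radius about $s$. On the whole disk, \eqref{eq:LY} gives the bound $|t|^C$. A second use of the two-constants theorem gives $\|\Lc_{\sigma+\ii t}^{n_3}\|_t\le|t|^{-\eps}$ for $\sigma$ in a fixed neighborhood of $\delta$. Iterating proves the proposition for large $|t|$.

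Suppose that \eqref{eq:cobound} holds for some $t\ne0$. Then for every $k\ge1$, the function $h_\delta u^k$ is an eigenfunction of $\Lc_{\delta+\ii kt}$ with eigenvalue of modulus one. This contradicts what we have just proved. So $\Lc_{\delta+\ii t}$ has spectral radius less than one for all $t\ne0$, and compactness handles the remaining range of $t$.
\end{proof}

Call a holomorphic function on $\re s>\delta$ \emph{tame} if it extends to a half-plane $\re s>\delta-\eps$ as a constant multiple of $1/(s-\delta)$ plus a holomorphic function of size $O(|s|^C)$. We always take $\delta-\eps>\delta_0$. Near $s=\delta$, let $\la(s)$ denote the perturbed leading eigenvalue of $\Lc_s$.

\begin{proposition}\label{prop:series}
Let $f:\Ac^*\to\mathbb{C}$ and $\ell:\Ac^*\to\mathbb{R}$ be such that $f$ and $\ell-r$ have Lipschitz norm at most $B$. Put $Z_n(s):=\sum_{w\in\Ac^n}f(w)e^{-s\ell(w)}$. There are a disk $\mathbb{D}$ about $\delta$ and a bounded holomorphic function $q$ on $\mathbb{D}$ such that
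$$
Z_n(s)=\mathbf{1}_{\mathbb{D}}(s)\,q(s)\la(s)^n+O(|s|^Ce^{-\eps n})\qquad(|\re s-\delta|\le\eps).
$$
In particular $\sum_nZ_n$ is tame, and its residue is positive if $f=1$. The disk and the exponents do not depend on $f,\ell$, and the bounds depend on them only through $B$.
\end{proposition}

\begin{proof}
Fix $\om_*\in\Omega$. By \eqref{eq:cocycle}, the function $f_s(w):=f(w)e^{-s(\ell(w)-r(w,\om_*))}$ has Lipschitz norm $O(|s|)$. For $u\in\Ac^k$, define $f_{s,u}(\om):=f_s(\om_1\cdots\om_ku)$, which has Lipschitz norm $O(|s|)$ on $\Omega$. Let $n/3\le k\le n/2$. Splitting off the last $k$ letters of each word gives
$$
Z_n(s)=\sum_{u\in\Ac^k}e^{-s\,r(u,\om_*)}\,(\Lc_s^{n-k}f_{s,u})(u\om_*)+O\big(|s|\theta^k\la(\sigma)^n\big).
$$
The moduli of the weights in this sum add up to $O(\la(\sigma)^k)$.

Near $\delta$, perturbation theory gives $\Lc_s^j=\la(s)^j\Pi_s+O(e^{-\eps j})$, with $\Pi_s$ holomorphic. On a small disk $\mathbb{D}$ we therefore have $Z_n=q_k\la^n+O(e^{-\eps n})$, where
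$$
q_k(s):=\la(s)^{-k}\sum_{u\in\Ac^k}e^{-s\,r(u,\om_*)}\,(\Pi_sf_{s,u})(u\om_*).
$$
Shrink $\mathbb{D}$ so that $|\log|\la||$ is much smaller than this $\eps$ on it. Comparing $k$ with $k+1$ for $n=2k+2$ shows that $q_k$ converges exponentially fast to a holomorphic limit $q$. This proves the formula on $\mathbb{D}$. Outside $\mathbb{D}$, it follows from Proposition \ref{prop:spectral} once the strip is thin enough.

By \eqref{eq:pressure}, $1-\la(s)$ has a simple zero at $\delta$, so $\sum_nZ_n$ is tame with residue $q(\delta)/|\la'(\delta)|$. If $f=1$, then $Z_n(\delta)\asymp1$, so $q(\delta)>0$.
\end{proof}

We pass from tame functions to asymptotics by a standard Tauberian argument; compare \cite{PS}.

\begin{lemma}\label{lem:tauber}
Suppose that $\int_0^\infty e^{-(s-\delta)t}u(t)\,dt$ converges absolutely for $\re s>\delta$ and is tame with residue $u_\infty$. Suppose also that either $u$ is Lipschitz, or $e^{\delta t}u(t)$ is non-negative and non-decreasing. Then $u(t)=u_\infty+O(e^{-\eps't})$, where $\eps'>0$ depends only on the exponents in the definition of tameness.
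\end{lemma}

\begin{proof}
Convolve $(u-u_\infty)\mathbf{1}_{[0,\infty)}$ with a smooth probability density rescaled to have support in $[-\tau,\tau]$. Laplace inversion along $\re s=\delta-\eps/2$ bounds the result by $O(\tau^{-C'}e^{-\eps t/2})$. Under either regularity assumption, it follows that $u(t)-u_\infty=O(\tau+\tau^{-C'}e^{-\eps t/2})$. Take $\tau=e^{-\eps't}$ with $\eps'=\eps/(2C'+2)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:count}}

(1) Consider the Poincar\'e series
$$
P(s):=\sum_{\ga\in\Ga}e^{-s\,\dist(X,\ga Y)}=\sum_{\ga\in\Ga}i(\ga Y,X)^{-s}.
$$
The elements $\ga$ for which $(\ga Y,X)$ has no inner marker lie in some $\Ga(R)$. They contribute a bounded holomorphic function on $\re s>\delta_0$. By Lemma \ref{lem:decomp}(3), the other elements contribute
$$
\sum_{a,b}\ \sum_{w\in\Ac^*}i(wbY,a^{-1}X)^{-s}.
$$
By Lemma \ref{lem:decomp}(2) and Proposition \ref{prop:series}, each inner sum is $(i(bY,o)\,i(a^{-1}X,o))^{-s}$ times a tame function with uniform bounds and positive residue. Lemma \ref{lem:ends} applies to all $a,b$ by the triangle inequality, and lets us sum over them. At least one pair $(a,b)$ occurs, since $\delta>\delta_0$. Hence $P$ is tame with positive residue. Now apply Lemma \ref{lem:tauber} to $e^{-\delta t}\#\{\ga:\dist(X,\ga Y)\le t\}$, whose transform is $P(s)/s$.

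\medskip
(2) Call a closed geodesic \emph{marked} if its pair $(g^+,g^-)$ has a marker. By \eqref{eq:near}, all marked closed geodesics meet $\Kc$ when $\Kc$ is large. An unmarked one that meets $\Kc$ is represented by an element $g$ whose axis contains a point $X$ at bounded distance from $o$. Normalizing $|g^-|_X=|g^+|_{gX}=1$ shows that $g\in\Ga(C)$, with $C$ depending on $\Kc$. So there are $O(e^{\delta_0R})$ of these of length at most $R$, and it remains to count the marked ones.

The markers of a marked pair $(g^+,g^-)$ form a $g$-invariant chain with finite intervals, on which $g$ acts without fixed points. This chain is therefore isomorphic to $\mathbb{Z}$, and its consecutive quotients spell a periodic bi-infinite word. By contraction, this word determines the pair up to the action of $\Ga$. The stabilizer of the pair in $\Ga/\Ga_0$ corresponds to the shifts that preserve the word.

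Conversely, let $w$ be a non-empty word. Then $w$ contracts $\overline U$ into $U$, and $w^{-1}$ contracts $\overline V$ into $V$. So $w$ fixes a filling pair in $U\times V$ and translates its geodesic. It is therefore pseudo-Anosov, its markers spell the periodic repetition of $w$, and
$$
\len(w)=r(w,w^\infty)=r(w)+\Phi(\xi_{w^\infty},w^{-1}y_0).
$$
Thus marked closed geodesics correspond bijectively to primitive cyclic words, and $\len-r$ is Lipschitz on $\Ac^*$.

Apply Proposition \ref{prop:series} with $f=1$ and $\ell=\len$. We claim that $q=1$. Fix $k$ and a point $\om_u\in[u]$ for each $u\in\Ac^k$. For real $\sigma$ near $\delta$ and $n\ge k$,
$$
Z_n(\sigma)=e^{O(\theta^k)}\sum_{u\in\Ac^k}(\Lc_\sigma^n\mathbf{1}_{[u]})(\om_u).
$$
After division by $\la(\sigma)^n$, each term is at most $C\nu_\sigma[u]$ and tends to $h_\sigma(\om_u)\nu_\sigma[u]$. Letting $n\to\infty$ and then $k\to\infty$ gives $q(\sigma)=\int h_\sigma\,d\nu_\sigma=1$, which proves the claim.

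Hence $\sum_{n\ge1}Z_n/n$ differs from $-\log(1-\la(s))$ by a holomorphic function near $\delta$. Elsewhere in the strip it is holomorphic and polynomially bounded. Differentiating, we see that
$$
\sum_{\mathfrak{c}\text{ marked}}\ \sum_{k\ge1}\len(\mathfrak{c})\,e^{-sk\len(\mathfrak{c})}
$$
is tame with residue $1$. Lemma \ref{lem:tauber} gives
$$
\sum_{k\len(\mathfrak{c})\le R}\len(\mathfrak{c})=\delta^{-1}e^{\delta R}+O\big(e^{(\delta-\eps)R}\big).
$$
The terms with $k\ge2$ contribute $O(Re^{\delta R/2})$, and summation by parts completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:mix}}\label{sec:mix}

By \eqref{eq:pressure}, the Poincar\'e series of $\Ga$ diverges at $\delta$. For such a group there is a $\delta$-dimensional conformal density on $\La$, unique up to scaling, and $\Ga$ acts ergodically on $\La\times\La$ for the product measure class. See \cite{Cou,Yang2}, and \cite[Section 3]{GekMa} for the present setting.

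We view the density as a $\Ga$-invariant Radon measure $\mu$ on $\MF$, whose support is the cone over $\La$, such that $\mu(e^tB)=e^{\delta t}\mu(B)$. Writing a filling pair as $(x,y)=(e^t\xi,\eta)$ with $(\xi,\eta)\in\Qc$, we define a measure $m$ on $\Qc$ by
\begin{equation}\label{eq:BM}
d\mu(x)\,d\mu(y)=e^{\delta t}\,dt\,dm(\xi,\eta).
\end{equation}
It is invariant under $\Ga$ and under the flow. Its quotient is the Bowen--Margulis measure $m_\Ga$, which is ergodic by the above.

Using a partition of unity, we may write the two test functions as $\Ga$-periodizations of compactly supported Lipschitz functions on $\Qc$, again denoted $\psi_1,\psi_2$. Before normalizing $m_\Ga$, their correlation is
$$
u(t):=\sum_{\ga\in\Ga}\int\psi_1\cdot(\psi_2\circ\ga^{-1}\phi_t)\,dm,
$$
a bounded Lipschitz function of $t$. By \eqref{eq:BM},
\begin{equation}\label{eq:laplace}
\int_0^\infty e^{-(s-\delta)t}u(t)\,dt=\iint\sum_{\ga:\,i(\ga x,y)>1}i(\ga x,y)^{-s}\,W(\ga,x,y)\,d\mu(x)\,d\mu(y),
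\end{equation}
where $W=0$ if $(\ga x,y)$ does not fill, and otherwise
$$
W(\ga,x,y):=\psi_1\Big(\frac{\ga x}{i(\ga x,y)},\,y\Big)\,\psi_2\Big(x,\,\frac{\ga^{-1}y}{i(\ga x,y)}\Big).
$$
Only $x,y$ in a compact subset of $\MF$ contribute. We show that the sum in \eqref{eq:laplace} is tame, uniformly in such $x,y$.

If a term is non-zero, then $(\ga x,y)$ satisfies \eqref{eq:join}, with $R$ depending only on the supports. So Proposition \ref{prop:gap} handles the terms without inner markers. In the other terms, $i(\ga x,y)>1$ holds automatically, and we write $\ga=awb$ by Lemma \ref{lem:decomp}(3).

Fix $a,b$ such that $W(awb,x,y)\ne0$ for some $w$. The point $X$ on the geodesic of $(awbx,y)$ with $|y|_X=1$ is at bounded distance from $o$. By \eqref{eq:near}, its distance from $ao$ is $\log\|a^{-1}y\|+O(1)$. Together with the symmetric argument for $b$, this gives
\begin{equation}\label{eq:ab}
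\|a^{-1}y\|\asymp e^{|a|},\qquad\|bx\|\asymp e^{|b|}.
\end{equation}
Put $x_w:=wbx/i(wbx,a^{-1}y)$, so that the first factor of $W$ is $\psi_1(ax_w,y)$. If $w,w'$ have the same first $k$ letters, then Lemma \ref{lem:metric} and \eqref{eq:ab} give
$$
\dist_{\MF}(ax_w,ax_{w'})\le e^{|a|}\cdot C\theta^k/\|a^{-1}y\|\le C\theta^k.
$$
The second factor is controlled by the last letters in the same way. Hence $w\mapsto W(awb,x,y)$ has uniformly bounded Lipschitz norm. By Lemma \ref{lem:decomp}(2) and Proposition \ref{prop:series}, the sum over $w$ is $(\|bx\|\,\|a^{-1}y\|)^{-s}$ times a tame function with uniform bounds. By \eqref{eq:ab} and Lemma \ref{lem:ends}, we may sum over $a,b$ and then integrate over $x,y$. So \eqref{eq:laplace} is tame, and Lemma \ref{lem:tauber} gives
$$
u(t)=u_\infty+O(e^{-\eps t}),
$$
with $\eps$ independent of $\psi_1,\psi_2$.

It remains to identify $u_\infty$. First take $\psi_1=\psi_2\ge0$ equal to $1$ on a large compact set. The set $\{x\in U:K<i(x,y_0)<2K\}$ lies in $\hU^\circ$ and has positive $\mu$-measure, and the same holds for its counterpart in $\hV^\circ$. For $x,y$ in these sets and $a=b=1$, we have $W=1$ for all $w$. These terms alone have positive residue, so $u_\infty>0$. If the ergodic measure $m_\Ga$ were infinite, the mean ergodic theorem would force $u_\infty=0$. Hence $m_\Ga$ is finite.

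Normalize $m_\Ga$ to have mass one. For arbitrary $\psi_1,\psi_2$, the mean ergodic theorem now identifies the limit of the correlation with the product of the integrals. This proves Theorem \ref{thm:mix}. \qed

\begin{thebibliography}{ABEM12}

\bibitem[AD01]{AD} J. Aaronson and M. Denker, \emph{Local limit theorems for partial sums of stationary sequences generated by Gibbs--Markov maps}, Stoch. Dyn. 1 (2001).

\bibitem[AH23]{AH} F. Arana-Herrera, \emph{Effective mapping class group dynamics I: counting lattice points in Teichm\"uller space}, Duke Math. J. 172 (2023).

\bibitem[ABEM12]{ABEM} J. Athreya, A. Bufetov, A. Eskin and M. Mirzakhani, \emph{Lattice point asymptotics and volume growth on Teichm\"uller space}, Duke Math. J. 161 (2012).

\bibitem[AG13]{AG} A. Avila and S. Gou\"ezel, \emph{Small eigenvalues of the Laplacian for algebraic measures in moduli space, and mixing properties of the Teichm\"uller flow}, Ann. of Math. 178 (2013).

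\bibitem[AGY06]{AGY} A. Avila, S. Gou\"ezel and J.-C. Yoccoz, \emph{Exponential mixing for the Teichm\"uller flow}, Publ. Math. IH\'ES 104 (2006).

\bibitem[AR12]{AR} A. Avila and M. J. Resende, \emph{Exponential mixing for the Teichm\"uller flow in the space of quadratic differentials}, Comment. Math. Helv. 87 (2012).

\bibitem[BLT23]{BLT} A. Backus, J. Leng and Z. Tao, \emph{The fractal uncertainty principle via Dolgopyat's method in higher dimensions}, arXiv:2302.11708.

\bibitem[BS85]{BS} J. Birman and C. Series, \emph{Geodesics with bounded intersection number on surfaces are sparsely distributed}, Topology 24 (1985).

\bibitem[Bon88]{Bon} F. Bonahon, \emph{The geometry of Teichm\"uller space via geodesic currents}, Invent. Math. 92 (1988).

\bibitem[CK26]{CK} I. Choi and D. M. Kim, \emph{Non-arithmeticity of length spectra of subgroups of mapping class groups}, arXiv:2605.13064.

\bibitem[CS24]{CS} M. Chow and P. Sarkar, \emph{Exponential prime orbit theorems for Anosov subgroups}, arXiv:2408.11274.

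\bibitem[Cou24]{Cou} R. Coulon, \emph{Patterson--Sullivan theory for groups with a strongly contracting element}, Ergodic Theory Dynam. Systems 44 (2024).

\bibitem[DMS24]{DMS} B. Delarue, D. Monclair and A. Sanders, \emph{Locally homogeneous Axiom A flows I: projective Anosov subgroups and exponential mixing}, arXiv:2403.14257.

\bibitem[Dol98]{Dol} D. Dolgopyat, \emph{On decay of correlations in Anosov flows}, Ann. of Math. 147 (1998).

\bibitem[DJ18]{DJ} S. Dyatlov and L. Jin, \emph{Dolgopyat's method and the fractal uncertainty principle}, Anal. PDE 11 (2018).

\bibitem[EM11]{EM} A. Eskin and M. Mirzakhani, \emph{Counting closed geodesics in moduli space}, J. Mod. Dyn. 5 (2011).

\bibitem[FM02]{FM} B. Farb and L. Mosher, \emph{Convex cocompact subgroups of mapping class groups}, Geom. Topol. 6 (2002).

\bibitem[FLP79]{FLP} A. Fathi, F. Laudenbach and V. Po\'enaru, \emph{Travaux de Thurston sur les surfaces}, Ast\'erisque 66--67 (1979).

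\bibitem[GM91]{GM} F. Gardiner and H. Masur, \emph{Extremal length geometry of Teichm\"uller space}, Complex Variables Theory Appl. 16 (1991).

\bibitem[Gek12]{Gek} I. Gekhtman, \emph{Dynamics of convex cocompact subgroups of mapping class groups}, arXiv:1204.1741.

\bibitem[GM23]{GekMa} I. Gekhtman and B. Ma, \emph{Dynamics of subgroups of mapping class groups}, arXiv:2311.03779.

\bibitem[HM79]{HM} J. Hubbard and H. Masur, \emph{Quadratic differentials and foliations}, Acta Math. 142 (1979).

\bibitem[Ker80]{Ker} S. Kerckhoff, \emph{The asymptotic geometry of Teichm\"uller space}, Topology 19 (1980).

\bibitem[Kha23]{Kha} O. Khalil, \emph{Exponential mixing via additive combinatorics}, arXiv:2305.00527.

\bibitem[LP23]{LP} J. Li and W. Pan, \emph{Exponential mixing of geodesic flows for geometrically finite hyperbolic manifolds with cusps}, Invent. Math. 231 (2023).

\bibitem[LS04]{LS} F. Luo and R. Stong, \emph{Dehn--Thurston coordinates for curves on surfaces}, Comm. Anal. Geom. 12 (2004).

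\bibitem[MM99]{MM} H. Masur and Y. Minsky, \emph{Geometry of the complex of curves I: hyperbolicity}, Invent. Math. 138 (1999).

\bibitem[MU03]{MU} R. D. Mauldin and M. Urba\'nski, \emph{Graph directed Markov systems}, Cambridge Tracts in Math. 148, 2003.

\bibitem[MP89]{MP} J. McCarthy and A. Papadopoulos, \emph{Dynamics on Thurston's sphere of projective measured foliations}, Comment. Math. Helv. 64 (1989).

\bibitem[Min96]{Min} Y. Minsky, \emph{Quasi-projections in Teichm\"uller space}, J. Reine Angew. Math. 473 (1996).

\bibitem[Mir04]{Mir} M. Mirzakhani, \emph{Simple geodesics on hyperbolic surfaces and the volume of the moduli space of curves}, Ph.D. thesis, Harvard University, 2004.

\bibitem[Miy14]{Miy} H. Miyachi, \emph{Unification of extremal length geometry on Teichm\"uller space via intersection number}, Math. Z. 278 (2014).

\bibitem[Nau05]{Naud} F. Naud, \emph{Expanding maps on Cantor sets and analytic continuation of zeta functions}, Ann. Sci. \'Ecole Norm. Sup. 38 (2005).

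\bibitem[PP87]{PP} A. Papadopoulos and R. Penner, \emph{A characterization of pseudo-Anosov foliations}, Pacific J. Math. 130 (1987).

\bibitem[PH92]{PH} R. Penner and J. Harer, \emph{Combinatorics of train tracks}, Ann. of Math. Studies 125, 1992.

\bibitem[PS98]{PS} M. Pollicott and R. Sharp, \emph{Exponential error terms for growth functions on negatively curved surfaces}, Amer. J. Math. 120 (1998).

\bibitem[PRL07]{PRL} F. Przytycki and J. Rivera-Letelier, \emph{Statistical properties of topological Collet--Eckmann maps}, Ann. Sci. \'Ecole Norm. Sup. 40 (2007).

\bibitem[Sto11]{Sto} L. Stoyanov, \emph{Spectra of Ruelle transfer operators for Axiom A flows}, Nonlinearity 24 (2011).

\bibitem[Yan19]{Yang} W. Yang, \emph{Statistically convex-cocompact actions of groups with contracting elements}, Int. Math. Res. Not. (2019), arXiv:1612.03648.

\bibitem[Yan22]{Yang2} W. Yang, \emph{Conformal dynamics at infinity for groups with contracting elements}, arXiv:2208.04861.

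\end{thebibliography}

\end{document}
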